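\documentclass[11pt,english]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{babel,amsthm,amsmath,amssymb,lmodern}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\bff}{\boldsymbol{f}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\bgamma}{\boldsymbol{\gamma}}
\newcommand{\bLambda}{\boldsymbol{\Lambda}}
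\newcommand{\bzero}{\boldsymbol{0}}
\newcommand{\mG}{\mathbf{G}}
\newcommand{\mH}{\mathbf{H}}
\newcommand{\mS}{\mathbf{S}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The method of invading domains for a viscous flow past a two-dimensional body\\ at arbitrary Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Leray's method approximates the steady flow past a planar body by flows in large discs, on the boundary of which the velocity is set equal to $\bu_\infty\neq\bzero$. Whether the limit flow tends to $\bu_\infty$ is an old question, which has been answered only when the Reynolds number or the total dissipation is below a threshold. We prove two results without such a restriction. First, the Dirichlet integral lost in the limit is either zero, in which case the limit flow tends to $\bu_\infty$, or larger than $8\pi|\bu_\infty|^2$, in which case it does not and an inviscid eddy of diverging size has formed. Second, every nondegenerate solution of the exterior problem is produced by Leray's method, and the error in a disc of radius $R$ is of the optimal order $R^{-1/4}$ in the Dirichlet norm. Both results come from an estimate of Morawetz type which is uniform in $R$. The existence of a solution at every Reynolds number is reduced to an a priori bound, but is not proved.
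\end{abstract}
\textit{\small Keywords:}{\small{} Navier-Stokes equations, Exterior domains, Leray solutions, Artificial boundary conditions}\\
\textit{\small MSC class:}{\small{} 76D05, 35Q30, 76D03, 35B40, 76D25}

\section{Introduction}

We consider the steady motion of a viscous incompressible fluid around a body $B$,
\begin{equation}
\begin{aligned}\Delta\bu-\nabla p&=\bu\cdot\nabla\bu+\bff\,, & \nabla\cdot\bu&=0\,,\\
\bu|_{\partial B}&=\bu^*\,, & \lim_{|\bx|\to\infty}\bu&=\bu_\infty\,,
\end{aligned}\label{eq:ns}
\end{equation}
in $\Omega=\R^2\setminus\overline B$. Here $B$ is a nonempty bounded open set with smooth boundary such that $\Omega$ is connected. The data are smooth, $\bff$ has bounded support, and $\bu^*$ has no flux through any component of $\partial B$. We take $\bu_\infty\neq\bzero$, so after a rotation and a dilation $\bu_\infty=\be_1$. The Reynolds number is then the size of $B$. No assumption is made on this size, nor on the size or the symmetry of the data.

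\citet{Leray} proposed to solve this problem by truncating it to a disc of radius $R$,
\begin{equation}
\begin{aligned}\Delta\bu_R-\nabla p_R&=\bu_R\cdot\nabla\bu_R+\bff\,, & \nabla\cdot\bu_R&=0\,,\\
\bu_R|_{\partial B}&=\bu^*\,, & \bu_R|_{|\bx|=R}&=\bu^R\,,
\end{aligned}\label{eq:nsR}
\end{equation}
with $\bu^R=\bu_\infty$. He showed that \eqref{eq:nsR} has solutions, and that their Dirichlet integrals are bounded independently of $R$. Along some radii $R_n\to\infty$, solutions $\bu_n$, which we extend by $\bu_\infty$, therefore converge with all derivatives on the bounded subsets of $\overline\Omega$. We call $(\bu_n)$ a Leray sequence and its limit $\bu$ a Leray solution. What is missing is the condition at infinity. After the work of \citet{GW} and \citet{Amick}, it was proved by \citet{KPR} that $\bu$ tends to some constant $\bu_0$, and the question is whether $\bu_0=\bu_\infty$. At small Reynolds numbers, \citet{FS} solved \eqref{eq:ns} by a different method, and \citet{KR} proved that $\bu_0=\bu_\infty$ for a body at rest; see \citet{GKR} for the whole plane. The best result known to us is due to \citet{Zhang}: if $\bff=\bzero$, $\bu^*=\bzero$ and $\limsup\int|\nabla\bu_n|^2<8\pi|\bu_\infty|^2$, then $\bu_0=\bu_\infty$. For a solution which does tend to $\bu_\infty$, the far field is well understood, see \citet{Babenko}, \citet{Sazonov}, \citet[Chapter XII]{Galdi}, and \citet{GuW} for the vorticity outside the wake. Such expansions were used by \citet{BHW} to choose better values of $\bu^R$ in computations. Above the thresholds just mentioned, however, it has not been known whether a solution of \eqref{eq:ns}, supposing that there is one, can be obtained from \eqref{eq:nsR} with $\bu^R=\bu_\infty$.

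Here we show that only the lost part of the Dirichlet integral matters. At any Reynolds number, the defect
\begin{equation}
\delta=\lim_{n\to\infty}\int_\Omega|\nabla\bu_n|^2-\int_\Omega|\nabla\bu|^2\label{eq:defect}
\end{equation}
of a Leray sequence obeys the alternative (Theorem~\ref{thm:gap})
\[
\delta=0\ \text{ and }\ \bu_0=\bu_\infty\,,\qquad\text{or}\qquad\delta>8\pi|\bu_\infty|^2\ \text{ and }\ \bu_0\neq\bu_\infty\,.
\]
We then show that every nondegenerate solution $\bu$ of \eqref{eq:ns} is a Leray solution, and that every Leray sequence with limit $\bu$ satisfies (Theorem~\ref{thm:conv})
\[
\|\nabla(\bu_n-\bu)\|_{L^2(\Omega)}\leq CR_n^{-1/4}\,.
\]
We do not exclude the second case of the alternative, so the solvability of \eqref{eq:ns} for all data remains open. Corollary~\ref{cor:exist} reduces it to an a priori bound outside one disc.

\paragraph{Notation}
We write $D_r=\{|\bx|<r\}$, $S_r=\partial D_r$, $\Omega_r=\Omega\cap D_r$, and we fix $r_0\geq1$ such that $D_{r_0}$ contains $\overline B$ and the support of $\bff$. We set $\ba^\perp=(-a_2,a_1)$, $\ba\wedge\bb=\ba^\perp\cdot\bb$, $(\nabla\bz)_{ij}=\partial_jz_i$ and $(\nabla\cdot\mS)_i=\sum_j\partial_jS_{ij}$. The $L^p$-norm is $\|\cdot\|_p$. The space of divergence-free fields in $H^1_0(\Omega_R)$ is $V_R$, and functions in $H_0^1$ are extended by zero. On $S_R$ we use $\|\bgamma\|_{H^{1/2}(S_R)}^2=\sum_k(R+|k|)|\hat\bgamma_k|^2$, where $\hat\bgamma_k$ are the Fourier coefficients in the angle. Finally,
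\[
\rho_r=\sqrt{r^2+|\bx|^2}\,,\qquad W=\rho_1^{-1/2}\mathrm e^{-c(|\bx|-x_1)}\,,\qquad M(\bz)^2=\sup_{r\geq1}\frac1r\int_{D_r}|\bz|^2\,,
\]
with a fixed $c>0$. The weight $W$ describes the wake, and it satisfies $\int_{S_r}W^2\lesssim r^{-1/2}$. The constants implied by $\lesssim$ never depend on $R$, $r$ or $n$.

\section{Estimates for the linear problem}

Let $R\geq4$, and let $\vartheta$ be a fixed smooth radial function with support in $D_1$ and integral one. We consider $\bz\in H_0^1(D_R)$ and $q\in L^2(D_R)$ such that
\begin{equation}
\partial_1\bz+\nabla q=\nabla\cdot\left(\mS-\bb\otimes\bz-\bz\otimes\bb\right)+\vartheta\bLambda\,,\qquad\nabla\cdot\bz=0\qquad\text{in }D_R\,,\label{eq:lin}
\end{equation}
where $\mS\in L^2(D_R)$, $\bLambda\in\R^2$, and $\bb\in H^1(D_R)$ is divergence-free. The viscous term will be a part of $\mS$. We define
\[
A^2=\|\nabla\bz\|_2^2+\|\bz\|_{L^2(D_1)}^2+\|\mS\|_2^2+\|\bb\wedge\bz\|_2^2+|\bLambda|^2\,,
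\]
\[
g=|\mS|+|\bb||\bz|+\frac{|\bLambda|}{\rho_1}\,,\qquad K_r^2=\int_{D_R}\frac{g^2}{\rho_r}\,.
\]

The equation is used in two ways. The first one is a localized energy balance. We have
\begin{equation}
\nabla\cdot(\bb\otimes\bz+\bz\otimes\bb)=\nabla(\bb\cdot\bz)+(\nabla\wedge\bz)\,\bb^\perp+(\nabla\wedge\bb)\,\bz^\perp\,,\label{eq:lamb}
\end{equation}
and the last term is orthogonal to $\bz$. Testing \eqref{eq:lin} with $\phi\bz$, for a Lipschitz function $\phi$ on $D_R$, thus gives
\begin{equation}
\left|\int_{D_R}\left(\tfrac12\,\partial_1\phi\,|\bz|^2+q\,\bz\cdot\nabla\phi\right)\right|\lesssim\|\phi\|_\infty A^2+\int_{D_R}g\,|\bz||\nabla\phi|\,.\label{eq:balance}
\end{equation}

The second one is a Cauchy-Riemann system. Let $\bk$ be the smooth radial field with $\nabla\cdot\bk=\vartheta$, so that $|\bk|\lesssim1/\rho_1$. The right-hand side of \eqref{eq:lin} is $\nabla\cdot\mG$, where
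\[
\mG=\mS-\bb\otimes\bz-\bz\otimes\bb+\bLambda\otimes\bk\,,\qquad|\mG|\lesssim g\,.
\]
Since $\partial_1z_1=-\partial_2z_2$, the equation reads
\[
(\partial_1+\mathrm i\partial_2)(q+\mathrm iz_2)=(\nabla\cdot\mG)_1+\mathrm i(\nabla\cdot\mG)_2\,.
\]
We extend $\mG$ by zero and define $\zeta$ by $\hat\zeta(\xi)=\sum_j\xi_j(\hat G_{1j}+\mathrm i\hat G_{2j})/(\xi_1+\mathrm i\xi_2)$. This is a combination of second order Riesz transforms of $\mG$. The weights $1/\rho_r$ are in the Muckenhoupt class $A_2$, with a constant which by scaling does not depend on $r$. Hence \citep[Chapter V]{Stein}
\begin{equation}
q+\mathrm iz_2=\zeta+h\,,\qquad\int_{\R^2}\frac{|\zeta|^2}{\rho_r}\lesssim K_r^2\,,\qquad h\text{ holomorphic in }D_R\,.\label{eq:CR}
\end{equation}
We fix the additive constant in $q$ by $\re h(\bzero)=0$.

Our main tool is the following bound. At the scale $r\sim R$ it comes from the multiplier $\nabla^\perp(x_1\psi)$ of \citet{Zhang}. To reach all smaller scales without loss, we use a weight of the kind introduced by \citet{Morawetz}, in the way \citet{PV} obtain Morrey bounds for the Helmholtz equation.

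\begin{prop}\label{prop:morrey}
For every $r\geq1$,
\[
\frac1r\int_{D_r}|\bz|^2\lesssim A^2+K_r^2\lesssim A^2+\int_{D_R}\frac{|\bb|^2|\bz|^2}{\rho_r}\,.
\]
\end{prop}

\begin{proof}
The second inequality holds because $\rho_r\geq\rho_1\geq1$ and $\rho_1^{-3}$ is integrable. We set $X=A^2+K_r^2$ and write $\bz=\nabla^\perp\psi$ with $\psi\in H_0^2(D_R)$. By \eqref{eq:balance} with $\phi=x_1$, and by testing \eqref{eq:lin} with $\psi\be_2$, we have
\[
\left|\int\left(\tfrac12|\bz|^2+qz_1\right)\right|\lesssim RA^2+\|g\|_2\|\bz\|_2\,,\qquad\left|\int\left(z_2^2-qz_1\right)\right|\lesssim\|g\|_2\|\bz\|_2\,.
\]
The pressure cancels in the sum. Since $\|g\|_2^2\leq(R+r)K_r^2$, we obtain
\begin{equation}
\|\bz\|_2^2\lesssim(R+r)X\,,\label{eq:top}
\end{equation}
which is the claim for $r\geq R/4$.

Let now $r\leq R/4$. By \eqref{eq:CR} and \eqref{eq:top}, the harmonic function $\im h=z_2-\im\zeta$ satisfies $\int_{D_R}|\im h|^2\lesssim RX$. Interior estimates and the Cauchy-Riemann equations give $|h|^2\lesssim X/R$ in $D_{R/2}$, and therefore
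\begin{equation}
\int_{D_{R/2}}\frac{q^2+g^2}{\rho_r}\lesssim X\,.\label{eq:pressure}
\end{equation}
The function $x_1/\rho_r$ is bounded by one and satisfies
\[
m:=\partial_1\frac{x_1}{\rho_r}=\frac{r^2+x_2^2}{\rho_r^3}\,,\qquad\left|\nabla\frac{x_1}{\rho_r}\right|^2=\frac{(r^2+x_2^2)^2+x_1^2x_2^2}{\rho_r^6}\leq\frac m{\rho_r}\,.
\]
We take $\phi=\chi x_1/\rho_r$ in \eqref{eq:balance}, where $0\leq\chi\leq1$ is supported in $D_{R/2}$, equals one in $D_{R/4}$, and $|\nabla\chi|\lesssim1/R$. This gives
\[
\int\chi m|\bz|^2\lesssim A^2+\int\chi\,(|q|+g)\,|\bz|\sqrt{\frac m{\rho_r}}+\frac1R\int_{D_{R/2}}\left(|\bz|^2+q^2+g^2\right).
\]
By Young's inequality, \eqref{eq:top} and \eqref{eq:pressure}, the left-hand side is $\lesssim X$. Since $m\gtrsim1/r$ in $D_r$, the claim follows.
\end{proof}

Inside the wake the transversal component obeys a better bound, up to the place where the wake meets $S_R$.

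\begin{prop}\label{prop:wake}
For every $\tau\in(0,1]$, with a constant independent of $\tau$,
\[
\int_{D_R}W^2z_2^2\lesssim\tau\|\nabla\bz\|_2^2+\frac{K_1^2}\tau\,.
\]
\end{prop}

\begin{proof}
Let $\ell=\tau\sqrt R\leq R/2$ and $\Sigma=D_R\setminus D_{R-\ell}$. By Poincar\'e's inequality $\int_\Sigma z_2^2\lesssim\ell^2\|\nabla\bz\|_2^2$. Since $W^2\lesssim1/R$ on $\Sigma$, the contribution of $\Sigma$ is $\lesssim\tau^2\|\nabla\bz\|_2^2$. By \eqref{eq:CR}, $\int_\Sigma|\zeta|^2\lesssim RK_1^2$, so there is $R'\in(R-\ell,R)$ with
\[
\int_{S_{R'}}|\im h|^2\lesssim\ell\|\nabla\bz\|_2^2+\frac{RK_1^2}\ell=\sqrt R\left(\tau\|\nabla\bz\|_2^2+\frac{K_1^2}\tau\right).
\]
For $0<s\leq R'$, the integral of $W^2$ over $D_{R'}\setminus D_{R'-s}$ is $\lesssim s/\sqrt R$. Thus $W^2\,\mathrm d\bx$ is a Carleson measure in $D_{R'}$ of norm $\lesssim R^{-1/2}$, and Carleson's inequality for Poisson integrals \citep[Chapter II]{Stein} gives
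\[
\int_{D_{R'}}W^2|\im h|^2\lesssim\frac1{\sqrt R}\int_{S_{R'}}|\im h|^2\,.
\]
Finally $\int W^2|\zeta|^2\lesssim K_1^2$, because $W^2\leq1/\rho_1$.
\end{proof}

\begin{rem}\label{rem:body}
The body is included as follows. Let $R\geq4r_0$, let $\bz$ and $\bb$ be as above, and suppose that
\[
\partial_1\bz+\nabla q=\nabla\cdot(\mS_0-\bb\otimes\bz-\bz\otimes\bb)+\bff_0
\]
holds in $\Omega_R$ only, with $\bff_0$ supported in $D_{r_0}$. Let $\lambda$ be the norm of $|\bz|+|\mS_0|+|\bb||\bz|+|\bff_0|$ in $L^2(D_{2r_0})$. We give $q$ mean zero in $\Omega_{2r_0}$, so that $\|q\|_{L^2(\Omega_{2r_0})}\lesssim\lambda$, and we extend it by zero to $B$. The equation then holds in $D_R$, with $\bff_0$ replaced by a distribution supported in $D_{r_0}$ whose $H^{-1}$-norm is $\lesssim\lambda$. Let $\bLambda$ be its integral. After subtracting $\vartheta\bLambda$ it vanishes on constants, so by Poincar\'e's inequality and the Riesz theorem it equals $\nabla\cdot\mS_1$, with $\mS_1$ vanishing outside $D_{2r_0}$. Hence \eqref{eq:lin} holds with $\mS=\mS_0+\mS_1$ and $\|\mS_1\|_2+|\bLambda|\lesssim\lambda$.
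\end{rem}

\section{Convergence for the nonlinear problem}

We need the following known facts on the behavior at infinity. The first statement is due to \citet{KPR}. The second one follows from the theorem of \citet{Sazonov} that such solutions are physically reasonable, and from the expansion of \citet{Babenko}, which is recalled in \citet[Theorem 1]{GuW}.

\begin{thm}\label{thm:known}
Let $\bu$ satisfy \eqref{eq:ns}, except possibly for the condition at infinity, and let $\nabla\bu\in L^2(\Omega)$. Then $\bu$ tends uniformly to a constant $\bu_0$ at infinity. If $\bu_0=\be_1$, then $\ba=\bu-\be_1$ satisfies, for some $c>0$ in the definition of $W$,
\begin{equation}
|a_1|\lesssim W+\frac1{\rho_1}\,,\qquad|a_2|\lesssim\frac1{\rho_1}\,.\label{eq:babenko}
\end{equation}
\end{thm}

Let $\kappa$ be the smallest constant such that
\begin{equation}
\left|\int_{\R^2}w_1|\bw|^2\right|\leq\kappa\,\|\nabla\bw\|_2\int_{\R^2}\left(w_1^2+3w_2^2\right)\label{eq:kappa}
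\end{equation}
for all divergence-free $\bw\in H^1(\R^2)$. It is finite by the Gagliardo-Nirenberg inequality, and \citet[inequality (3.5)]{Zhang} proves that $\kappa^{-2}>8\pi$. This numerical value is the only result of that paper on which we rely.

\begin{thm}\label{thm:gap}
Let $(\bu_n)$ be a Leray sequence with limit $\bu$. Then the limit in \eqref{eq:defect} exists and depends only on $\bu$, and the following statements are equivalent:
\begin{enumerate}
\item[(a)] $\bu$ tends to $\be_1$ at infinity;
\item[(b)] $\delta=0$, that is, $\nabla\bu_n\to\nabla\bu$ in $L^2(\Omega)$;
\item[(c)] $\delta<\kappa^{-2}$;
\item[(d)] there is $C>0$ such that $\int_{\Omega_r}|\bu_n-\be_1|^2\leq Cr$ for all $n$ and all $r\geq1$.
\end{enumerate}
If they fail, there are points $\bx_n$ and lengths $\ell_n\to\infty$ such that a subsequence of $\bu_n(\bx_n+\ell_n\,\cdot)$ converges in $L^2_{\mathrm{loc}}$ to $\be_1+\bw$, where $\bzero\neq\bw\in H^1(\R^2)$. This limit is a steady Euler flow in a disc, a half-plane or the plane, and $\bw$ vanishes outside this set.
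\end{thm}

We call a solution $\bu$ of \eqref{eq:ns} with $\nabla\bu\in L^2(\Omega)$ \emph{nondegenerate} if $\bz=\bzero$ is the only solution with $\nabla\bz\in L^2(\Omega)$ of
\begin{equation}
\Delta\bz-\nabla q=\bu\cdot\nabla\bz+\bz\cdot\nabla\bu\,,\qquad\nabla\cdot\bz=0\,,\qquad\bz|_{\partial B}=\bzero\,,\qquad\lim_{|\bx|\to\infty}\bz=\bzero\,.\label{eq:kernel}
\end{equation}

\begin{thm}\label{thm:conv}
Let $\bu$ be a nondegenerate solution of \eqref{eq:ns}, and let $C_0>0$. There are $\varepsilon,C,R_0>0$ with the following property. If $R\geq R_0$, if $\bu^R$ has no flux through $S_R$, and if
\[
\eta:=\|\bu^R-\bu\|_{H^{1/2}(S_R)}\leq C_0R^{-1/4}\,,
\]
then \eqref{eq:nsR} has a solution with $\|\nabla(\bu_R-\bu)\|_{L^2(\Omega_R)}\leq\varepsilon$, and every such solution satisfies
\begin{equation}
\|\nabla(\bu_R-\bu)\|_{L^2(\Omega_R)}\leq C\eta\,.\label{eq:error}
\end{equation}
For $C_0$ large enough, the choice $\bu^R=\be_1$ is admissible. Consequently $\bu$ is a Leray solution, and every Leray sequence with limit $\bu$ satisfies $\|\nabla(\bu_n-\bu)\|_{L^2(\Omega)}=O(R_n^{-1/4})$.
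\end{thm}

\begin{rem}
For general $\bu_\infty$, the threshold in (c) is $\kappa^{-2}|\bu_\infty|^2$. Since $\delta\leq\lim\int|\nabla\bu_n|^2$, Theorem~\ref{thm:gap} contains the criterion of \citet{Zhang} for smooth bodies. If $\bff=\bzero$ and $\bu^*=\bzero$, then $\delta$ is the power of the drag minus $\int_\Omega|\nabla\bu|^2$. A Leray solution therefore either satisfies the energy equality or misses it by more than $8\pi|\bu_\infty|^2$.
\end{rem}

\begin{rem}
The rate $R^{-1/4}$ in $\Omega$ cannot be improved when the net force has a nonzero component along $\be_1$. In that case Babenko's expansion shows that $u_1$ varies by $\gtrsim r^{-1/2}$ on an arc of $S_r$ of length $\sqrt r$, so that $\int_{|\bx|>R}|\nabla\bu|^2\gtrsim R^{-1/2}$. If $\bu^R$ is taken from an asymptotic expansion of $\bu$, then \eqref{eq:error} bounds the error in $\Omega_R$ by the remainder of the expansion on $S_R$, with no loss in $R$.
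\end{rem}

\begin{cor}\label{cor:exist}
For $t\in[0,1]$ consider \eqref{eq:ns} with the data $\be_1+t(\bu^*-\be_1)$ and $t\bff$. Suppose that there is $r_1\geq r_0$ such that all solutions of these problems with finite Dirichlet integral satisfy $\int_{|\bx|>r_1}|\nabla\bu|^2<8\pi$. Then \eqref{eq:ns} has a solution, which is a Leray solution.
\end{cor}

In the proofs, $\bv^*$ is a smooth divergence-free field on $\R^2$ with compact support, equal to $\bu^*-\be_1$ on $\partial B$. Solutions of \eqref{eq:ns} and \eqref{eq:nsR} are extended to $B$ by $\be_1+\bv^*$. Three lemmas are postponed to the end.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Testing \eqref{eq:nsR} with $\bu_n-\be_1-\bv^*$ gives $\int_\Omega|\nabla\bu_n|^2=P(\bu_n)$, where
\[
P(\bu)=\int_\Omega\nabla\bu:\nabla\bv^*-\int_\Omega\left(\bu\cdot\nabla\bv^*+\bff\right)\cdot\left(\bu-\be_1-\bv^*\right).
\]
These integrals extend over a bounded set, so $\delta=P(\bu)-\int_\Omega|\nabla\bu|^2$.

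Assume (a). We write $\ba=\bu-\be_1=\nabla^\perp\psi$, and for large $r$ we give $\psi$ mean zero in $\Sigma=D_{2r}\setminus D_r$. Let $\chi_r=\chi(\cdot/r)$, where $0\leq\chi\leq1$ is smooth, supported in $D_2$, and equal to one in $D_1$. We test \eqref{eq:ns} with $\nabla^\perp(\chi_r\psi)-\bv^*$ and integrate by parts in the convective term. Since $\bu$ is bounded and $\|\psi\|_{L^2(\Sigma)}\lesssim r\|\ba\|_{L^2(\Sigma)}$, the terms containing derivatives of $\chi_r$ are
\[
\lesssim\frac1r\|\ba\|_{L^2(\Sigma)}^2+\frac1r\|\ba\|_{L^2(\Sigma)}\|\nabla\ba\|_{L^2(\Sigma)}\,.
\]
By \eqref{eq:babenko}, $\|\ba\|_{L^2(\Sigma)}^2\lesssim r^{1/2}$, so $\int_\Omega\chi_r|\nabla\bu|^2=P(\bu)+O(r^{-1/2})$. This proves (b). For later use we note that it also proves, for every solution of \eqref{eq:ns} with finite Dirichlet integral,
\begin{equation}
\int_{|\bx|>r}|\nabla\bu|^2\lesssim r^{-1/2}\,.\label{eq:tail}
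\end{equation}

Clearly (b) implies (c). If (d) holds, then $\int_{\Omega_r}|\bu-\be_1|^2\leq Cr$, so the constant $\bu_0$ of Theorem~\ref{thm:known} is $\be_1$, which is (a). It remains to show that if (d) fails, then an Euler flow appears and $\delta\geq\kappa^{-2}$.

Let $\bz_n=\bu_n-\be_1$. Remark~\ref{rem:body} applies with $\mS_0=\nabla\bz_n$, $\bb=\bz_n/2$ and $\bff_0=-\bff$. Since $\bb\wedge\bz_n=0$, the quantity $A$ is bounded, and Proposition~\ref{prop:morrey} gives
\begin{equation}
m_n(r):=\frac1r\int_{D_r}|\bz_n|^2\lesssim1+\int_{\R^2}\frac{|\bz_n|^4}{\rho_r}\qquad\text{for all }r\geq1\,.\label{eq:mn}
\end{equation}
If (d) fails, then $\sup_rm_n(r)\to\infty$ along a subsequence. Let $L$ be a large number, to be chosen independently of $n$. The function $m_n$ is continuous and tends to zero at infinity, so there is a largest $r_n$ with $m_n(r_n)=L$. We have $r_n\to\infty$, because the $m_n$ are uniformly bounded on bounded intervals. We set
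\[
\gamma_n=\sup_{s\geq r_n}\frac1s\int_{D_s}|\bz_n|^4\,.
\]
For fixed $n$, let $t_k=2^kr_n$, $\mu_k=m_n(t_k)\leq L$, $\Sigma_k=D_{t_k}\setminus D_{t_{k-1}}$ and $d_k=\int_{\Sigma_k}|\nabla\bz_n|^2$. Ladyzhenskaya's inequality in $\Sigma_k$ gives
\[
\frac1{t_k}\int_{\Sigma_k}|\bz_n|^4\lesssim\mu_kd_k+\frac{L^2}{t_k}\,,\qquad k\geq1\,.
\]
Hence \eqref{eq:mn} yields, for $j\geq0$ and with $C_1$ independent of $n$ and $L$,
\[
\mu_j\leq Y_j:=C_1\Bigl(1+\gamma_n+\frac{L^2}{r_n}+\sum_{k>j}\mu_kd_k\Bigr)\,.
\]
The sum vanishes for large $j$, and $Y_{j-1}\leq(1+C_1d_j)Y_j$. With $E=\sup_n\|\nabla\bz_n\|_2^2$ we obtain
\[
L=\mu_0\leq C_1\mathrm e^{C_1E}\Bigl(1+\gamma_n+\frac{L^2}{r_n}\Bigr)\,.
\]
We choose $L=3C_1\mathrm e^{C_1E}$. Then $\gamma_n>1$ for large $n$, so there are $s_n\geq r_n$ with
\[
\int_{D_{s_n}}|\bz_n|^4\geq s_n\,,\qquad\int_{D_{2s_n}}|\bz_n|^2\leq2Ls_n\,.
\]
We apply Lemma~\ref{lem:bubble} with $\sigma_n=1$ and $\mG_n=\mS_n+\bLambda_n\otimes\bk$, for which $\int_{D_{2s_n}}|\mG_n|^2\lesssim\log s_n$. It provides the Euler flow, with $\ell_n=\sqrt{s_n}$ and $\|\nabla\bw\|_2^2\geq\kappa^{-2}$. For fixed $T$, the image of $D_T$ under the rescaling has an area which tends to zero, so removing it does not change the weak limit of the gradients. Therefore
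\[
\|\nabla\bw\|_2^2\leq\lim_{n\to\infty}\int_{|\bx|>T}|\nabla\bu_n|^2=\delta+\int_{|\bx|>T}|\nabla\bu|^2\,,
\]
and $T\to\infty$ gives $\delta\geq\kappa^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
We may assume that $\eta\leq1$. We first lift $\bgamma=\bu^R-\bu$. Its normal component cannot be lifted by a small field in a thin layer, so we use a potential flow. Let $\varphi$ be harmonic in $D_R$ with $\partial_r\varphi=\bgamma\cdot\bn$ on $S_R$. The tangential derivative of $\varphi$ on $S_R$ is, up to sign, the conjugate function of $\bgamma\cdot\bn$. Hence $\|\nabla\varphi\|_{H^{1/2}(S_R)}\lesssim\eta$ and $\|\nabla^2\varphi\|_2\lesssim\eta$. The inequality $4\pi\int_{D_R}|h|^4\leq(\int_{S_R}|h|^2)^2$ of \citet{Carleman} for holomorphic functions gives $\|\nabla\varphi\|_4\lesssim\eta$.

The field $\bgamma-\nabla\varphi$ is tangent to $S_R$. It is therefore the trace of $\nabla^\perp\Psi$, where $\Psi$ vanishes on $S_R$ and in $D_{R-1}$, and $\|\Psi\|_{H^2}\lesssim\eta$. We write $\nabla\varphi=\nabla^\perp\varphi^*$ with $\varphi^*(\bzero)=0$, and with the cut-off $\chi_{r_0}$ of the previous proof we set
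\[
\bbeta'=\nabla^\perp\left(\Psi-\chi_{r_0}\varphi^*\right),\qquad\bbeta=\nabla\varphi+\bbeta'\,.
\]
The field $\bbeta$ is divergence-free, vanishes in $D_{r_0}$, equals $\bgamma$ on $S_R$, and satisfies
\[
\|\nabla\bbeta\|_2+\|\bbeta\|_4+\|\bbeta'\|_2\lesssim\eta\,.
\]

We write $\bu_R=\bu+\bbeta+\bz$ with $\bz\in V_R$, and $\ba=\bu-\be_1$. The term $\partial_1\nabla\varphi$ is absorbed by the pressure. Thus \eqref{eq:nsR} is the case $\sigma=1$ of
\begin{equation}
\Delta\bz-\nabla q=\bu\cdot\nabla\bz+\bz\cdot\nabla\bu+\sigma\,\bz\cdot\nabla\bz-\sigma\,\nabla\cdot\mH(\bz)\,,\qquad\sigma\in[0,1]\,,\label{eq:homotopy}
\end{equation}
where
\[
\mH(\bz)=\nabla\bbeta-\bbeta'\otimes\be_1-(\ba+\bz)\otimes\bbeta-\bbeta\otimes(\ba+\bz)-\bbeta\otimes\bbeta\,.
\]
By \eqref{eq:babenko} we have $\ba\in L^4$, so $\|\mH(\bz)\|_2\leq C_2\eta(1+\|\bz\|_4)$. We apply Lemma~\ref{lem:apriori} with $\theta=1/(2C_0C_2)$, which provides $\varepsilon_0$. For large $R$, every solution of \eqref{eq:homotopy} with $\|\nabla\bz\|_2\leq\varepsilon_0$ satisfies $\|\mH(\bz)\|_2\leq C_2\eta+\frac12\|\mH(\bz)\|_2$, and hence
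\begin{equation}
\|\nabla\bz\|_2\lesssim\eta\,.\label{eq:zeta}
\end{equation}
With $\varepsilon=\varepsilon_0/2$ this proves \eqref{eq:error}.

For fixed $R$, equation \eqref{eq:homotopy} is a fixed point problem for a compact map of $V_R$. By \eqref{eq:zeta} it has no solution with $\|\nabla\bz\|_2=\varepsilon_0$ when $R$ is large. For $\sigma=0$ it is linear and has only the zero solution, so its Leray-Schauder degree in the ball of radius $\varepsilon_0$ is $\pm1$. Hence it has a solution in this ball for $\sigma=1$. By \eqref{eq:zeta}, this solution satisfies $\|\nabla(\bu_R-\bu)\|_2\lesssim\eta$, which is less than $\varepsilon$ for large $R$.

Let finally $\bu^R=\be_1$, so that $\bgamma=-\ba$. Outside $D_{r_0}$, the field $\ba$ solves the Stokes system with right-hand side $\nabla\cdot(\ba\otimes\bu)$, and $\bu$ is bounded. The trace theorem, interior estimates on discs of unit size, and \eqref{eq:babenko} give
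\[
\eta^2\lesssim\int_{D_{R+3}\setminus D_{R-3}}|\ba|^2\lesssim R^{-1/2}\,.
\]
So this choice is admissible and $\bu$ is a Leray solution. Any Leray sequence with limit $\bu$ satisfies $\nabla\bu_n\to\nabla\bu$ in $L^2(\Omega)$ by Theorem~\ref{thm:gap}. It therefore satisfies \eqref{eq:error} for large $n$, and \eqref{eq:tail} bounds the error outside $D_{R_n}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exist}]
Leray's bound on the Dirichlet integrals is uniform in $t$, and the proof of Theorem~\ref{thm:gap} is unchanged if $\bu_n$ belongs to a parameter $t_n$ with $t_n\to t$. For $t=0$ the only solution of \eqref{eq:nsR} with $\bu^R=\be_1$ is the constant $\be_1$, and it has degree one. By the continuation theorem of \citet{LS}, for each $R$ a connected set of solutions joins it to a solution with $t=1$. On this set $I=\int_{|\bx|>r_1}|\nabla\bu_R|^2$ is continuous, and it vanishes at $t=0$.

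Suppose that $I$ takes the value $8\pi$ for arbitrarily large $R$. A subsequence of these solutions has $\delta\leq8\pi<\kappa^{-2}$, so it converges strongly to a solution of the exterior problem with $I=8\pi$, contrary to the hypothesis. Hence for all large $R$ there is a solution with $t=1$ and $I<8\pi$, and Theorem~\ref{thm:gap} applies to these solutions.
\end{proof}

The integral identity in the next lemma, and the rescaling by the square root of the radius, are taken from \citet{Zhang}. The extraction of a nonzero limit is the usual argument of \citet{Lions}.

\begin{lem}\label{lem:bubble}
Let $\bz_n\in H_0^1(D_{R_n})$ be divergence-free, with $\|\nabla\bz_n\|_2$ bounded, and let
\[
\partial_1\bz_n+\sigma_n\,\bz_n\cdot\nabla\bz_n+\nabla q_n=\nabla\cdot\mG_n\quad\text{in }D_{R_n}\,,
\]
where $\sigma_n\to\sigma\geq0$ and $\mG_n$ is extended by zero. Suppose that for some $s_n\to\infty$,
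\[
\int_{D_{s_n}}|\bz_n|^4\gtrsim s_n\,,\qquad\int_{D_{2s_n}}|\bz_n|^2\lesssim s_n\,,\qquad\int_{D_{2s_n}}|\mG_n|^2=o(s_n)\,.
\]
Then there are points $\bx_n$ such that a subsequence of $\bz_n(\bx_n+\sqrt{s_n}\,\cdot)$ converges weakly in $H^1_{\mathrm{loc}}$ to some $\bw\in H^1(\R^2)$, $\bw\neq\bzero$. It solves $(\be_1+\sigma\bw)\cdot\nabla\bw+\nabla q=\bzero$ in a disc, a half-plane or the plane, it vanishes outside this set, and $\sigma\kappa\|\nabla\bw\|_2\geq1$.
\end{lem}

\begin{proof}
Let $\ell_n=\sqrt{s_n}$. The fields $\bv_n=\bz_n(\ell_n\,\cdot)$ are bounded in $H^1(D_{2\ell_n})$. Summing over the squares $Q$ of the unit lattice which meet $D_{\ell_n}$, we find
\[
1\lesssim\sum_Q\|\bv_n\|_{L^4(Q)}^4\lesssim\max_Q\|\bv_n\|_{L^4(Q)}^2\sum_Q\|\bv_n\|_{H^1(Q)}^2\,.
\]
So the maximum is bounded from below. We translate the center of a maximizing square to the origin. The translated fields are bounded in $H^1(D_{\ell_n/2})$, and a subsequence converges weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^4_{\mathrm{loc}}$ to a divergence-free $\bw\in H^1(\R^2)$, $\bw\neq\bzero$. Along a further subsequence the images of the discs $D_{R_n}$ converge to a set $\mathcal D$, outside which $\bw$ vanishes. Since $\bw\neq\bzero$, this set is a disc, a half-plane or the plane. The rescaled $\mG_n$ tend to zero in $L^2_{\mathrm{loc}}$. Hence, with $\bv=\be_1+\sigma\bw$,
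\[
\int(\bv\cdot\nabla\bw)\cdot\nabla^\perp\Psi=0
\]
for all $\Psi\in C_c^\infty(\mathcal D)$, and by density for all $\Psi\in H^2(\R^2)$ with compact support which vanish outside $\mathcal D$.

We write $\bw=\nabla^\perp\psi$ and $\Sigma=D_{2T}\setminus D_T$. If $\mathcal D\neq\R^2$ we take $\psi=0$ outside $\mathcal D$, and otherwise we give $\psi$ mean zero in $\Sigma$. In both cases $\|\psi\|_{L^p(\Sigma)}\lesssim T\|\bw\|_{L^p(\Sigma)}$ for $p=2,3$ and large $T$. We choose $\Psi=\phi\psi$ with $\phi=x_1\chi(\bx/T)$. Since $\bv\cdot\nabla\psi=w_2$, an integration by parts gives
\[
\frac12\int(\bv\cdot\nabla\phi)|\bw|^2+\int w_2\,\bw\cdot\nabla^\perp\phi+\int\psi\,\bw\cdot\left(\bv\cdot\nabla\nabla^\perp\phi\right)=0\,.
\]
The last term is $\lesssim\int_\Sigma(|\bw|^2+|\bw|^3)$, which tends to zero as $T\to\infty$. In the other two, $\nabla\phi$ is bounded and tends to $\be_1$. Therefore
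\[
\int\left(w_1^2+3w_2^2\right)=-\sigma\int w_1|\bw|^2\,,
\]
and \eqref{eq:kappa} gives the last assertion.
\end{proof}

\begin{lem}\label{lem:quartic}
If $\bz\in H^1(\R^2)$ has compact support, then $\int|\bz|^4/\rho_1\lesssim M(\bz)^2\|\nabla\bz\|_2^2$.
\end{lem}

\begin{proof}
Let $\Sigma_0=D_1$ and $\Sigma_k=D_{2^k}\setminus D_{2^{k-1}}$. Let $\nu_k$ be the quadratic mean of $|\bz|$ on $\Sigma_k$, and $d_k=\|\nabla\bz\|_{L^2(\Sigma_k\cup\Sigma_{k+1})}$. Then $2^k\nu_k^2\lesssim M(\bz)^2$, and by Ladyzhenskaya's inequality
\[
\int\frac{|\bz|^4}{\rho_1}\lesssim\sum_k2^k\nu_k^2d_k^2+\sum_k2^k\nu_k^4\,.
\]
The first sum has the claimed bound. By Poincar\'e's inequality $\nu_k\leq\nu_{k+1}+Cd_k$, so for each $k$ either $\nu_k\leq10Cd_k$ or $\nu_k\leq\frac{10}9\nu_{k+1}$. Hence
\[
\sum_k2^k\nu_k^4\leq100C^2\sum_k2^k\nu_k^2d_k^2+\frac12\Bigl(\frac{10}9\Bigr)^4\sum_k2^k\nu_k^4\,.
\]
The sums are finite and $(10/9)^4<2$, so the last term can be absorbed.
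\end{proof}

\begin{lem}\label{lem:apriori}
Let $\bu$ be a nondegenerate solution of \eqref{eq:ns} and let $\theta>0$. There are $\varepsilon_0,C,R_0>0$ such that, for $R\geq R_0$, $\sigma\geq0$ and $\mH\in L^2(\Omega_R)$, every solution $\bz\in V_R$ of
\begin{equation}
\Delta\bz-\nabla q=\bu\cdot\nabla\bz+\bz\cdot\nabla\bu+\sigma\,\bz\cdot\nabla\bz-\nabla\cdot\mH\label{eq:pert}
\end{equation}
with $\sigma\|\nabla\bz\|_2\leq\varepsilon_0$ satisfies
\[
\|\nabla\bz\|_2\leq C\|\mH\|_2\,,\qquad\|\bz\|_4\leq\theta R^{1/4}\|\mH\|_2\,.
\]
\end{lem}

\begin{proof}
Let $\ba=\bu-\be_1$, $M=M(\bz)$ and $\epsilon=\sigma\|\nabla\bz\|_2\leq1$. The statement is invariant under $(\bz,\mH,\sigma)\mapsto(t\bz,t\mH,\sigma/t)$ for $t>0$. Since $\bz$ vanishes in $B$, we have $\|\bz\|_{H^1(D_T)}\leq C_T\|\nabla\bz\|_{L^2(D_T)}$ for $T\geq r_0$.

We first bound $M$. Remark~\ref{rem:body} applies with $\mS_0=\nabla\bz+\mH$, $\bb=\ba+\sigma\bz/2$ and $\bff_0=\bzero$. We have $\lambda\lesssim\|\nabla\bz\|_{L^2(D_{2r_0})}+\|\mH\|_2$ and $\bb\wedge\bz=\ba\wedge\bz$. From $|\ba|^2\lesssim1/\rho_1$ and Lemma~\ref{lem:quartic} we get
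\begin{equation}
K_1^2\lesssim\|\mH\|_2^2+\int\frac{|\nabla\bz|^2}{\rho_1}+\int\frac{|\bz|^2}{\rho_1^2}+\epsilon^2M^2\,.\label{eq:K}
\end{equation}
In $\ba\wedge\bz=a_1z_2-a_2z_1$ the wake multiplies only $z_2$. So by \eqref{eq:babenko} and Proposition~\ref{prop:wake},
\begin{equation}
\|\ba\wedge\bz\|_2^2\lesssim\int\frac{|\bz|^2}{\rho_1^2}+\tau\|\nabla\bz\|_2^2+\frac{K_1^2}\tau\,.\label{eq:wedge}
\end{equation}
A dyadic decomposition gives, for $T\geq r_0$,
\begin{equation}
\int\frac{|\bz|^2}{\rho_1^2}\lesssim\int_{D_T}|\bz|^2+\frac{M^2}T\,.\label{eq:hardy}
\end{equation}
Proposition~\ref{prop:morrey} gives $M^2\lesssim A^2+K_1^2$. We insert the last three bounds with $\tau=1$. For a fixed large $T$ and for $\epsilon$ small, the terms in $M^2$ are absorbed, and
\begin{equation}
M\lesssim\|\nabla\bz\|_2+\|\mH\|_2\,.\label{eq:M}
\end{equation}

Suppose that the first inequality of the lemma fails for all $\varepsilon_0$, $C$ and $R_0$. Then there are solutions with $R_n\to\infty$, $\|\nabla\bz_n\|_2=1$, $\sigma_n\to0$ and $\|\mH_n\|_2\to0$. A subsequence converges weakly in $H^1_{\mathrm{loc}}$ to a field $\bz$ with $\nabla\bz\in L^2$. It satisfies the first three equations of \eqref{eq:kernel}, and $M(\bz)<\infty$ by \eqref{eq:M}.

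We check that $\bz$ tends to zero at infinity. By Ladyzhenskaya's inequality and interpolation, $\int_{D_r}|\bz|^{5/2}\lesssim r$ for $r\geq1$. Hence $\mathbf N=\ba\otimes\bz+\bz\otimes\ba$ is in $L^{5/2}(\R^2)$. In the whole plane $\bz$ solves the Oseen system, with a right-hand side equal to $\nabla\cdot\mathbf N$ plus a distribution of compact support. The Oseen fundamental solution tends to zero at infinity, and its gradient is in $L^{5/3}(\R^2)$ \citep[Section VII.3]{Galdi}. The volume potential $\bv$ of this right-hand side therefore tends to zero at infinity. The field $\bz-\bv$ is tempered and divergence-free, and its curl is annihilated by $\Delta-\partial_1$, so it is a polynomial. Since $M(\bz)<\infty$, this polynomial is zero. Thus $\bz$ solves \eqref{eq:kernel}, and $\bz=\bzero$ by nondegeneracy.

It follows that $\bz_n\to\bzero$ in $L^p_{\mathrm{loc}}$ for all $p<\infty$. Let $\psi_n$ be the stream function of $\bz_n$ with mean zero in $D_1$. Testing \eqref{eq:pert} with $\nabla^\perp(\chi_T\psi_n)$, for fixed $T\geq r_0$, shows that $\nabla\bz_n\to\bzero$ in $L^2_{\mathrm{loc}}$. By \eqref{eq:hardy} and \eqref{eq:M}, $\int|\bz_n|^2/\rho_1^2\to0$. Then $K_1\to0$ by \eqref{eq:K}, and since $\tau$ is arbitrary in \eqref{eq:wedge}, $\|\ba\wedge\bz_n\|_2\to0$. Testing \eqref{eq:pert} with $\bz_n$ and using \eqref{eq:lamb}, we reach the contradiction
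\[
1=\|\nabla\bz_n\|_2^2=-\int\mH_n:\nabla\bz_n-\int(\nabla\wedge\bz_n)\,\ba\wedge\bz_n\to0\,.
\]

Suppose now that the second inequality fails for all $\varepsilon_0$ and $R_0$. Then there are solutions with $R_n\to\infty$, $\|\mH_n\|_2=1$, $\sigma_n\|\nabla\bz_n\|_2\to0$ and $\|\bz_n\|_4^4\geq\theta^4R_n$. By the first inequality and \eqref{eq:M}, both $\|\nabla\bz_n\|_2$ and $M(\bz_n)$ are bounded. Since
\[
\|\bz_n\|_4^4\lesssim\|\bz_n\|_2^2\|\nabla\bz_n\|_2^2\lesssim R_n\|\nabla\bz_n\|_2^2\,,
\]
the norms $\|\nabla\bz_n\|_2$ are also bounded from below, so $\sigma_n\to0$. The hypotheses of Lemma~\ref{lem:bubble} hold with $s_n=R_n$ and $\mG_n=\mS_n+\bLambda_n\otimes\bk-\ba\otimes\bz_n-\bz_n\otimes\ba$, because $\|\mG_n\|_2^2\lesssim\log R_n$. Its conclusion $\sigma\kappa\|\nabla\bw\|_2\geq1$ is impossible for $\sigma=0$.
\end{proof}

\end{document}
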